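\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\def\eps{{\varepsilon}}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\q}{\mathbf q}
\newcommand{\x}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\bone}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\lcm}{lcm}

\title{The critical exponent in the inhomogeneous Duffin--Schaeffer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11J83, 11J20, 11K60}
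\keywords{Inhomogeneous approximation, Duffin--Schaeffer conjecture, GCD sums, linear forms}

\begin{document}

\begin{abstract}
We prove a corrected form of the inhomogeneous Duffin--Schaeffer conjecture. Let $\gamma$ be any real number and $\psi$ any non-negative function. If $\sum(\varphi(q)/q)^{2+\eps}\psi(q)$ diverges for some $\eps>0$, then for almost every $x$ the inequality $|qx-n-\gamma|<\psi(q)$ has infinitely many solutions in coprime integers $n,q$. For every $\gamma\neq0$, the number $2$ cannot be lowered. The conjecture had predicted the exponent $1$, and was disproved in 2026 for non-zero rational shifts and certain irrational ones. Our result shows that it is nevertheless true, for all shifts, under the hypothesis of Duffin and Schaeffer's 1941 theorem. We also obtain versions for linear forms and for Hausdorff measures.
\end{abstract}

\maketitle

\section{Introduction}

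\subsection{Results}

Given $\gamma\in\RR$ and $\psi:\NN\to\RR_{\geq0}$, let $W'(\psi,\gamma)$ be the set of $x\in[0,1]$ for which
\[
|qx-n-\gamma|<\psi(q),\qquad \gcd(n,q)=1,
\]
has infinitely many solutions $(n,q)\in\ZZ\times\NN$. Our main result assumes nothing about the regularity or decay of $\psi$, and nothing about $\gamma$.

\begin{theorem}\label{thm:main}
Let $\gamma\in\RR$ and $\psi:\NN\to\RR_{\geq0}$. If
\begin{equation}\label{eq:div}
\sum_{q=1}^\infty\Big(\frac{\varphi(q)}q\Big)^{2+\eps}\psi(q)=\infty
\end{equation}
for some $\eps>0$, then $\Leb(W'(\psi,\gamma))=1$.
\end{theorem}

The exponent is the right one at every non-zero shift.

\begin{theorem}\label{thm:sharp}
Let $\gamma\neq0$, and let $F:(0,1]\to\RR_{\geq0}$ satisfy $F(s)/s^2\to\infty$ as $s\to0$. Then there is a function $\psi$ with $\sum_qF(\varphi(q)/q)\psi(q)=\infty$ and $\Leb(W'(\psi,\gamma))=0$.
\end{theorem}

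So the infimum of those $s$ for which $\sum(\varphi(q)/q)^s\psi(q)=\infty$ forces full measure is exactly $2$ whenever $\gamma\neq0$. For $\gamma=0$ it is $1$, by the theorem of Koukoulopoulos and Maynard~\cite{KM}.

\begin{remark*}
We do not decide whether $\eps=0$ is allowed in Theorem~\ref{thm:main}.
\end{remark*}

H\"older's inequality gives $\big(\sum\frac{\varphi(q)}q\psi(q)\big)^3\leq\big(\sum\psi(q)\big)^2\sum\big(\frac{\varphi(q)}q\big)^3\psi(q)$. Hence the case $\eps=1$ of Theorem~\ref{thm:main} extends the theorem of Duffin and Schaeffer~\cite{DS} to all shifts, with its coprimality condition intact.

\begin{corollary*}
If $\sum\psi(q)=\infty$ and
\[
\limsup_{M\to\infty}\ \frac{\sum_{q\leq M}\varphi(q)\psi(q)/q}{\sum_{q\leq M}\psi(q)}>0,
\]
then $\Leb(W'(\psi,\gamma))=1$ for every $\gamma\in\RR$.
\end{corollary*}

Ram\'irez~\cite{Rforms} proved the homogeneous Duffin--Schaeffer conjecture for systems of linear forms. The case of one form has the following inhomogeneous counterpart.

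\begin{theorem}\label{thm:forms}
Let $\gamma\in\RR$, $\eps>0$, $m\geq1$, and let $\psi:\ZZ^m\setminus\{0\}\to\RR_{\geq0}$ satisfy
\[
\sum_{\q\neq0}\Big(\frac{\varphi(\gcd(\q))}{\gcd(\q)}\Big)^{2+\eps}\psi(\q)=\infty .
\]
Then for almost every $\x\in\RR^m$ there are infinitely many $(n,\q)$ with $|\q\cdot\x-n-\gamma|<\psi(\q)$ and $\gcd(n,\q)=1$.
\end{theorem}

\subsection{Context}

Sz\"usz~\cite{Sz} extended Khintchine's theorem to arbitrary shifts. Ram\'irez~\cite{R17} showed that monotonicity cannot be dropped from that extension, and proposed the \emph{inhomogeneous Duffin--Schaeffer conjecture}: $W'(\psi,\gamma)$ should have full measure whenever $\sum\varphi(q)\psi(q)/q=\infty$. The \emph{weak} conjecture is the same statement with the coprimality condition omitted. The closest earlier results are these.
\begin{itemize}
\item Yu~\cite{Yu} and Chow and Technau~\cite{CT} proved cases of the weak conjecture, with restrictions on $\psi$.
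\item Hauke and Ram\'irez~\cite{HR} proved the analogue of the full conjecture in dimensions three and higher.
\item Beresnevich, Hauke, and Velani~\cite{BHV} proved the weak conjecture for rational shifts. A preprint of OpenAI~\cite{OAI} proves it for all shifts.
\item Hauke-Treuer, Maynard, and Pollington~\cite{HMP}, and independently He and Liao~\cite{HL}, disproved the full conjecture for non-zero rationals and for certain irrationals that are extremely well approximable. The case of non-Liouville shifts is raised as an open problem in~\cite{HMP}.
\end{itemize}
After these counterexamples, one wants to know which divergence condition does produce coprime solutions. Theorems~\ref{thm:main} and~\ref{thm:sharp} answer this up to the $\eps$. We do not use the theorem of~\cite{OAI}, which gives no information about $\gcd(n,q)$.

\subsection{Idea of the proof}

For $\gamma=a/b$, the centers $(n+\gamma)/q$ repeat unless one asks that $\gcd(bn+a,q)=1$. Together with $\gcd(n,q)=1$, this removes two residue classes for each prime dividing $q$. That mechanism drives the counterexamples in~\cite{HMP,HL}, and it explains the exponent $2$.

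For irrational $\gamma$ there is no fixed second class. We show that almost all harmful overlaps occur among denominators $Nu/v$ having a common ``pivot'' $N$, and that they accumulate only if some multiple of $\gamma$, read off from $v$, is very close to a simple rational. That rational supplies the second class. One denominator may need many such rationals, but we arrange that each prime is sieved by at most one of them.

Pivots come from the work of Koukoulopoulos and Maynard~\cite{KM}, as recast by Green and Walker~\cite{GW} and by Hauke, Vazquez Saez, and Walker~\cite{HVW}. Proposition~\ref{prop:box} is a variant of their argument. Numerator conditions adapted to the shift appear in~\cite{CT,BHV}. The extraction of pivots at small scales, the alternative between equidistribution and a rational model, and the use of enlarged grids and small deletions all have counterparts in~\cite{OAI}.

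The additional difficulty here is that the coprime numerators form a thin set. It could be swallowed by the exceptional set of an argument for the weak conjecture. So we must control how the second class of one denominator lines up with both classes of another. This is done in Section~\ref{sec:proof}.

\subsection{Hausdorff measure analogue}

Let $f$ be a dimension function with $f(r)/r$ monotonic, and suppose $\psi(q)/q\to0$. Apply Theorem~\ref{thm:main} to $q\mapsto qf(\psi(q)/q)$ and then use the Mass Transference Principle~\cite{BV}. It follows that $\mathcal H^f(W'(\psi,\gamma))=\mathcal H^f([0,1])$ whenever $\sum(\varphi(q)/q)^{2+\eps}qf(\psi(q)/q)=\infty$.

\subsection{Contents of the paper}

Section~\ref{sec:notation} reduces Theorem~\ref{thm:main} to a second moment estimate. Section~\ref{sec:ingredients} develops general tools, and Section~\ref{sec:lemmas} constructs the weights. The estimate is proved in Section~\ref{sec:proof}. Theorems~\ref{thm:sharp} and~\ref{thm:forms} are proved in Section~\ref{sec:rest}.

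\section{Notation, conventions, and initial reductions}\label{sec:notation}

The letter $p$ is reserved for primes, $\nu_p$ is the $p$-adic valuation, and $\|\cdot\|$ is the distance to $\ZZ$. The functions $\omega,\Omega,d$ count distinct prime factors, all prime factors, and divisors. An integer is \emph{$T$-smooth} if its prime factors are all at most $T$, and \emph{$T$-rough} if they all exceed $T$. Measures of $1$-periodic sets, and integrals of $1$-periodic functions, are taken over one period. Until Section~\ref{sec:rest}, implied constants are absolute unless a dependence is indicated. We write $\Delta^{O(1)}$ for a quantity between $\Delta^{-C}$ and $\Delta^{C}$.

Put $\delta_q=\psi(q)/q$. Let $I(q,n)$ be the open interval with center $(n+\gamma)/q$ and radius $\delta_q$, and let $A_q=\bigcup_{n\in\ZZ}I(q,n)$. The \emph{mass} of $q$ is $\mu(q)=\varphi(q)\delta_q$, and the mass of a pair $(q,r)$ is $\mu(q)\mu(r)$. We extend $\mu$ additively to sets of integers and sets of pairs.

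A \emph{block} with parameters $\rho\in(0,1]$ and $K$ is a finite set $Q\subset\NN$ on which $\psi>0$, such that
\[
\rho/2<\varphi(q)/q\leq\rho\quad(q\in Q),\qquad \mu(Q)=K\geq2/\rho,
\]
and such that either $\psi\leq1/2$ throughout $Q$ or $\psi>1/2$ throughout $Q$. In a block,
\begin{equation}\label{eq:basic}
q/\varphi(q)\leq K,\qquad \sum_{p\mid q}\frac1p\leq\log K,\qquad\sum_{q\in Q}\psi(q)\leq K^2 .
\end{equation}

A \emph{sieve weight} for $q$ is a function $w_q=\prod_{p\mid q}w_{q,p}$ on $\ZZ$ whose factors are of two kinds. Either $w_{q,p}(n)=(1-1/p)\bone_{p\nmid n}$, or $p$ is odd and $w_{q,p}$ is the indicator of the integers avoiding $0$ and one other class modulo $p$. In the second case we say $p$ is \emph{sieved}. In both cases the mean of $w_{q,p}$ is $\bar w_{q,p}=1-2/p+O(p^{-2})$, and it is at least $1/4$. Set
\[
f_q=\sum_{n\in\ZZ}w_q(n)\bone_{I(q,n)},\qquad\text{so that}\qquad\int f_q\asymp\rho\mu(q).
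\]

\begin{proposition}\label{prop:main}
Let $0<\eta\leq1/10$, and let $Q$ be a block with $K$ sufficiently large in terms of $\eta$. Then there are sieve weights and $1$-periodic measurable functions $0\leq g_q\leq f_q$ such that
\[
\sum_{q\in Q}\int(f_q-g_q)\ll1\qquad\text{and}\qquad\int\Big(\sum_{q\in Q}g_q\Big)^2\ll(\rho K)^2+\rho K^{1+O(\eta)}.
\]
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
We may assume that $\eps\leq1$, and that the non-zero values of $\psi$ are all at most $1/2$ or all greater than $1/2$. Let $M\geq1$. There is some $\rho\in\{1,\frac12,\frac14,\dots\}$ for which the integers $q>M$ with $\rho/2<\varphi(q)/q\leq\rho$ have mass greater than $K:=2M\rho^{-1-\eps/2}$, since otherwise the series~\eqref{eq:div} would converge. Passing to a finite subset and decreasing $\psi$, we obtain a set of mass exactly $K$. (If $\psi>1/2$, take a minimal subset of mass at least $K$ and decrease one value. If that value falls to $1/2$ or below, drop the element and decrease $K$ by at most $1/2$.) For large $M$ this is a block, and $\rho K\gg K^{\eps/3}$.

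Apply Proposition~\ref{prop:main} with $\eta$ small in terms of $\eps$, and put $F_M=\sum g_q/\sum\int f_q$. The functions $F_M$ are bounded in $L^2$. Replacing $g_q$ by $f_q$ changes $F_M$ by $o(1)$ in $L^1$ as $M\to\infty$. For an integer $h\neq0$, the Chinese remainder theorem gives
\[
\Big|\sum_{n\bmod q}w_q(n)e^{2\pi ihn/q}\Big|\leq h^22^{\omega(q)} .
\]
Indeed, the factor belonging to $p^e\,\|\,q$ vanishes unless $p^{e-1}\mid h$, and has modulus at most $2$ if $p\nmid h$. Hence $\hat f_q(h)=o(\int f_q)$ as $q\to\infty$. It follows that $F_M\to1$ weakly in $L^2$.

Let $U$ be the set of points lying in no $I(q,n)$ with $q>M_0$ and $\gcd(n,q)=1$. For $M\geq M_0$ we have $0=\int_UF_M\to\Leb(U)$. So $U$ is null for every $M_0$.
\end{proof}

Equidistribution takes the place of a zero-one law here, as it does in~\cite{BHV,OAI}. From now until the end of Section~\ref{sec:proof}, we fix $\eta$ and a block $Q$ with $K$ large.

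\section{Essential ingredients}\label{sec:ingredients}

\subsection{Overlaps}

For $q,r\in Q$ write
\[
q'=\frac q{\gcd(q,r)},\quad r'=\frac r{\gcd(q,r)},\quad D=D(q,r)=\lcm(q,r)\max(\delta_q,\delta_r)=\max\big(r'\psi(q),q'\psi(r)\big).
\]
For $j\in\ZZ$, the solutions of $nr'-n'q'=j$ are $(n_0+mq',n_0'+mr')$, and one period contains $\gcd(q,r)$ of them. Let $O_j=O_j(q,r)$ be the union of the corresponding intersections $I(q,n)\cap I(r,n')$. These all have the same length, and are empty unless
\begin{equation}\label{eq:j}
|j+(r'-q')\gamma|<2D.
\end{equation}
Let $W(j)$ be the mean of $w_q(n)w_r(n')$ over $m$. It is the product of the local means $W_p(j)$, $p\mid qr$. The contribution $\Pi_j$ of these solutions to $\int f_qf_r$ satisfies
\begin{equation}\label{eq:Pi}
\Pi_j\leq2\gcd(q,r)\min(\delta_q,\delta_r)W(j)=2\psi(q)\psi(r)W(j)/D .
\end{equation}
The next lemma is a version of the overlap estimate of Pollington and Vaughan~\cite{PV}.

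\begin{lemma}\label{lem:overlap}
For any sieve weights and any $q,r\in Q$, one can declare $O(\log K)$ integers $j$ to be \emph{special} in such a way that
\[
\sum_{j\text{ not special}}\Pi_j\ll\bone_{D\geq1}\,\rho^2\mu(q)\mu(r)L(q,r),\qquad L(q,r):=\exp\Big(2\sum_{p\mid q'r',\ p>D}\frac1p\Big).
\]
\end{lemma}

\begin{proof}
If $D<1$, declare every $j$ satisfying~\eqref{eq:j} special. Let $D\geq1$, and put $V_p(j)=W_p(j)/(\bar w_{q,p}\bar w_{r,p})$, where a missing factor is read as $1$. If $p\mid q'$, then $V_p(j)=w_{q,p}(j/r')/\bar w_{q,p}$, and similarly if $p\mid r'$. If $p\nmid q'r'$, then the zeros of the two local weights occur at different $m$ unless $j$ lies in a set $R_p$ of at most four classes modulo $p$. So $V_p(j)\leq1+C\bone_{R_p}(j)/p$ with $C$ absolute.

Call $j$ special if it satisfies~\eqref{eq:j} and $\sum_{p>D,\,j\in R_p}1/p\geq1$. Each $p>D$ has $j\in R_p$ for $O(1)$ values of $j$ in this range. By~\eqref{eq:basic}, there are $O(\log K)$ special $j$. For the other $j$ we have $\prod_{p>D}V_p(j)\ll L(q,r)$.

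It remains to show that $\prod_{p\leq D}V_p(j)$ has sum $O(D)$ over~\eqref{eq:j}. Expand $\prod(1+C\bone_{R_p}/p)$ as a sum over squarefree $D$-smooth $e$. The term $e$ has coefficient $C^{\omega(e)}/e$ and confines $j$ to at most $4^{\omega(e)}$ progressions modulo $e$. Brun's sieve~\cite[Chapter~2]{HaRi} says that $O(y\prod(1-k_p/p))$ of any $y$ consecutive integers avoid $k_p\leq\min(2,p-1)$ given classes modulo each $p\leq y^2$. So for $e\leq\sqrt D$, the factors with $p\mid q'r'$ have sum $O(D/e)$ on each progression. For $e>\sqrt D$ we use the trivial bound $O(\sqrt D\log^22D)$. Summing over $e$ gives $O(D)$.
\end{proof}

\subsection{Pivots}

Given $N\in\NN$, write each $q\in Q$ as $q=Nu_q/v_q$ with $\gcd(u_q,v_q)=1$. Then $v_q\mid N$. For $H\in\{1,2,4,\dots\}$ and $\tau>0$, the \emph{cloud} with \emph{pivot} $N$ and \emph{capacity} $H\tau$ is
\[
\mathcal C(N,H,\tau)=\{q\in Q: H/2<u_q\leq H,\ \tau/2<v_q\psi(q)\leq\tau\}.
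\]
Choose $u$ uniformly from $\{1,\dots,H\}$, and independently choose $v\mid N$ with probability $\varphi(N/v)/N$. The valuations of $v$ at different primes are independent, and
\begin{equation}\label{eq:prob}
\Pr(e\mid u)\leq1/e,\qquad\Pr(e\mid v)\leq1/e\qquad(e\in\NN).
\end{equation}
Since $N/v_q$ divides $q$, we have $\mu(q)\leq\tau\varphi(N/v_q)/N$ on the cloud. So a subset of the cloud has mass at most $H\tau$ times its probability.

We will use the following form of Rankin's trick. If a random integer $u$ satisfies~\eqref{eq:prob} and $T$ is large, then the $(1/\log T)$-th power of its $T$-smooth part has bounded mean. Therefore
\begin{equation}\label{eq:rankin}
\Pr(\text{the $T$-smooth part of $u$ is at least }T^s)\ll e^{-s}.
\end{equation}

A \emph{$t$-box} is given by two clouds $\mathcal C(N,H,\tau)$ and $\mathcal C(N,H',\tau')$ with $H\tau'\leq4t$ and $H'\tau\leq4t$. It consists of the pairs $(q,r)$ in their product with $\gcd(u_qv_q,u_rv_r)=1$. For such pairs,
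\begin{equation}\label{eq:boxpair}
q'=u_qv_r,\qquad r'=u_rv_q,\qquad\lcm(q,r)=Nu_qu_r .
\end{equation}
A subset of the box has mass at most $H\tau H'\tau'\leq16t^2$ times its probability, where the four variables are chosen independently.

\begin{proposition}\label{prop:box}
Let $0<\eps\leq1/10$ and $t>0$, and let $\cE\subset Q^2$ consist of pairs with $D\leq t$. Then $\mu(\cE)\ll_\eps K^{1+\eps}t^{1-\eps}$.

Suppose moreover that $\mu(\cE)\geq K^{1+\eps}t^{1-\eps}/\Lambda$ with $\Lambda\geq1$. Then some $t$-box contains a subset of $\cE$ of mass $\gg_\eps t^2\Lambda^{-3}$, and has
\[
t\Lambda^{-4}\ll_\eps H\tau,\ H'\tau',\ H\tau',\ H'\tau\ll_\eps t\Lambda^4 .
\]
\end{proposition}

\begin{proof}
Let $\lambda$ be large in terms of $\eps$. Put $\lambda_p=\min(\lambda,p^{1/20})$ and $c_p=(1-\lambda_p^{10}/p)^{-1}\leq4$. For a non-empty $\cF\subset\cE$ and a finite set of primes $\cP$, let $h(n)=\prod_{p\in\cP}\lambda_p^{\nu_p(n)}$. Define the \emph{quality}
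\[
\Phi=\mu(V)^{-1-\eps}\prod_{p\in\cP}c_p^{-1}\sum_{(q,r)\in\cF}\mu(q)\mu(r)h(q'r'),
\]
where $V$ is the set of integers occurring in $\cF$. Start with $\cF=\cE$ and $\cP=\emptyset$. We treat in turn each prime $p$ dividing an element of $Q$. We shrink $\cF$ so that, for some $k=k_p$, every remaining pair has $\nu_p(q)=k$ or $\nu_p(r)=k$.

Let $\alpha_i$ be the proportion of $\mu(V)$ with valuation $i$. Let $m_{ij}$ be the proportion of the sum in $\Phi$ coming from valuations $(i,j)$. Restricting to the cell $(i,i)$ multiplies $\Phi$ by at least $m_{ii}/\alpha_i^{1+\eps}$. Restricting to a cell $(i,j)$ with $i\neq j$, and adding $p$ to $\cP$, multiplies it by at least $m_{ij}\lambda_p^{|i-j|}/(4(\alpha_i+\alpha_j)^{1+\eps})$. Since $\sum m_{ij}=1$, one of these factors is $\gg1$. This suffices for $p\leq\lambda^{20}$.

Let $p>\lambda^{20}$. If one of the factors is at least $1$, we use it. Otherwise
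\[
m_{ii}\leq\alpha_i^{1+\eps},\qquad m_{ij}\leq4(\alpha_i+\alpha_j)^{1+\eps}\lambda^{-|i-j|}\quad(i\neq j).
\]
Summing gives $\max_i\alpha_i^\eps\geq1-O(1/\lambda)$. So some $k$ has $a:=1-\alpha_k\ll1/(\eps\lambda)$. Let $s_1$ and $s_2$ be the totals of the $m_{ij}$ having exactly one and exactly two indices different from $k$. Then $s_2\ll a^{1+\eps}$ and $s_1+s_2\geq a$. As $\lambda$ is large, $s_2\leq a/2\leq s_1$, and so $s_2\ll s_1^{1+\eps}$. Delete the pairs counted by $s_2$. If $s_1\geq2\lambda^{10}/p$, also add $p$ to $\cP$; then $\Phi$ is multiplied by at least $(1-s_2+(\lambda-1)s_1)/c_p\geq1$. If not, $\Phi$ is multiplied by at least $1-s_2\geq\max(\frac12,1-O_\eps(p^{-1-\eps}))$.

At the end, $\Phi\gg_\eps\mu(\cE)/K^{1+\eps}$. With $N=\prod p^{k_p}$, every pair in $\cF$ has $\gcd(u_qv_q,u_rv_r)=1$. Partition $V$ into clouds with $\tau\in t2^{\ZZ}$. Since $u_rv_q\psi(q)\leq t$ and $u_qv_r\psi(r)\leq t$, every pair in $\cF$ lies in a $t$-box formed by two of these clouds.

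For one such box, let $\sigma t^2$ be the mass of $\cF$ in it, and let $\kappa t$ be the sum of the masses of $V$ in its two clouds. By~\eqref{eq:prob}, each of $h(u)^{10}$ and $h(v)^{10}$ has mean at most $\prod_\cP c_p$. By H\"older's inequality, the box contributes at most $(\sigma t^2)^{9/10}(H\tau'\cdot H'\tau)^{1/10}\prod_\cP c_p$ to the sum in $\Phi$. Once $H\tau'$ and $H'\tau$ are fixed, either cloud determines the other, so the numbers $(\kappa t)^{1+\eps}$ have sum $\ll\mu(V)^{1+\eps}$. Now sum over the dyadic values $H\tau',H'\tau\leq4t$. We find a box with
\[
\Phi\ll t^{1-\eps}\sigma^{9/10}\kappa^{-1-\eps}.
\]
As $\sigma\leq\min(16,\kappa^2)$, the right side is $\ll t^{1-\eps}\sigma^{1/3}\ll t^{1-\eps}$. This is the first claim. Under the second hypothesis we get $\sigma\gg_\eps\Lambda^{-3}$ and $\kappa\ll_\eps\Lambda$. Each cloud then has mass at least $\sigma t/\kappa\gg_\eps t\Lambda^{-4}$, and its capacity is no smaller. The other bounds follow from $\sigma t^2\leq H\tau H'\tau'$ and $H\tau',H'\tau\leq4t$.
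\end{proof}

\begin{lemma}\label{lem:anatomy}
We have $\sum_{q,r\in Q,\ D\geq1}\mu(q)\mu(r)L(q,r)\ll K^2$.
\end{lemma}

\begin{proof}
Let $t\in\{1,2,4,\dots\}$ and $y=\max(t,K^{1/4})$. Call a pair with $t/2<D\leq t$ bad if $\sum_{p\mid q'r',\,p>y}1/p\geq1$. By~\eqref{eq:prob}, the function $\exp(y\sum_{p\mid u,\,p>y}1/p)$ has bounded mean, and likewise for $v$. So the bad pairs in any $t$-box have mass $\ll t^2e^{-y}$. Proposition~\ref{prop:box}, with $\eps=1/10$, now shows that the bad pairs have total mass at most $y^{-20}$. Since $L\leq K^4$, they contribute $O(1)$ after summation over $t$.

The other pairs have $L\ll1$ if $t\geq K^{1/4}$, and $L\ll\log^2K$ if $t<K^{1/4}$. Those of the latter kind have mass $\ll K^{3/2}$, by Proposition~\ref{prop:box}.
\end{proof}

\subsection{Two counting lemmas}

The first is a bilinear form of a standard lemma of Vinogradov.

\begin{lemma}\label{lem:rotation}
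There is an absolute $C$ with the following property. Let $0<\sigma\leq1/2$, $0<t\leq\sigma^C$, $M_1,M_2\geq1$, and $M_1M_2\geq\sigma^{-C}$. Suppose $\|mn\beta-\alpha\|\leq t$ for at least $\sigma M_1M_2$ pairs of positive integers $m\leq M_1$, $n\leq M_2$. Then $\|k\beta\|\leq\sigma^{-C}t/(M_1M_2)$ for some $1\leq k\leq\sigma^{-C}$.
\end{lemma}

\begin{proof}
Suppose first that $\|m\beta-\alpha\|\leq t$ for at least $\max(2,\sigma M)$ integers $m\in[0,M]$, where $t/\sigma$ is small. Two solutions differ by some $k\leq\min(M,2/\sigma)$, and $\zeta:=\|k\beta\|\leq2t$. If $\zeta>0$, each progression modulo $k$ contains $\ll(1+\zeta M/k)t/\zeta$ solutions. Hence $\sigma M\ll kt/\zeta+Mt$, which gives $\zeta\ll t/(\sigma^2M)$.

Now assume $M_1\geq M_2$. At least $\sigma M_2/2$ values of $n$ have at least $\sigma M_1/2$ solutions $m$. By the first paragraph and the pigeonhole principle, a single $k\ll1/\sigma$ satisfies $\|nk\beta\|\ll t/(\sigma^2M_1)$ for $\gg\sigma^2M_2$ positive $n\leq M_2$. The same holds for $n=0$. Apply the first paragraph again, to $k\beta$.
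\end{proof}

\begin{lemma}\label{lem:sparse}
Let $b\in\NN$, let $R=1$ or $R\geq2$, and put $S=bR$. Let $\Gamma$ be the set of positive reduced fractions $x/y\neq1$ such that $b\mid x-y$ and, if $R\geq2$, also $|x/y-1|\leq1/R$. Then $xy\geq S$ on $\Gamma$.

Let $(\alpha_m)$ and $(\beta_n)$ be non-negative and supported on $Z$-smooth integers, $Z\geq2$, and suppose at most $M$ of the $\alpha_m$ are non-zero. Then for every $\eps>0$,
\[
\sum_{m/n=x/y\in\Gamma}\frac{\alpha_m\beta_n}{\sqrt{xy}}\ll_\eps(MSZ)^\eps M^{1/4}S^{-1/2}\|\alpha\|_2\|\beta\|_2 .
\]
\end{lemma}

\begin{proof}
The first claim follows from $|x-y|\geq b$. Below, $\lesssim$ hides a factor $O_\eps((MSZ)^{O(\eps)})$.

Let $c$ be a positive rational. Two distinct reduced fractions in $c\Gamma$ satisfy $b\mid x_1y_2-x_2y_1\neq0$. Those with $x\asymp X$ and $y\asymp Y$ are therefore $\gg b/Y^2$ apart. They lie in an interval of length $\ll X/(YR)$, so there are $\ll1+XY/S$ of them. By Rankin's trick, the $Z$-smooth pairs with $\log xy>4\log^2(2MSZ)$ have $\sum1/(xy)\lesssim1/S$. Thus, for $U\geq1$,
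\begin{equation}\label{eq:sparse}
\sum_{\substack{x/y\in c\Gamma,\ xy\geq U\\ xy\ Z\text{-smooth}}}\frac1{xy}\lesssim\frac1U+\frac1S .
\end{equation}

Take $U=S\sqrt M$. The same count, with $xy\geq S$, shows that the elements of $\Gamma$ with $xy\leq U$ have $\sum(xy)^{-1/2}\lesssim\sqrt U/S$. By Cauchy--Schwarz, their contribution is acceptable.

Let $k(x/y)=(xy)^{-1/2}$ on the rest of $\Gamma$, and $k=0$ elsewhere. By Cauchy--Schwarz in $n$ and Schur's test, it suffices to show that $\sum_{m_1,n}k(m/n)k(m_1/n)\lesssim\sqrt M/S$ for each $m$, where $m,m_1,n$ range over the supports. Put $z=mm_1/\gcd(m,m_1)^2$. Let $e$ be the integer whose valuation at each prime is the median of the valuations of $m,m_1,n$. Given $m$ and $m_1$, it has $d(z)$ possible values. If $e/n=x_0/y_0$ in lowest terms, then a non-zero term equals $1/(x_0y_0\sqrt z)$. It also has $x_0y_0\sqrt z>U$ and $x_0/y_0\in(e/m)\Gamma$. By~\eqref{eq:sparse}, the sum over $n$ is
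\[
\lesssim\frac{d(z)}{\max(U,\sqrt z)}+\frac{d(z)}{S\sqrt z}.
\]
There are at most $M$ values of $m_1$, and each $z$ arises from at most $d(z)$ of them. The total is $\lesssim M/U+\sqrt M/S$.
\end{proof}

\section{Lemmas}\label{sec:lemmas}

\subsection{Levels}

Let $B$ be a large absolute constant. The exponents hidden in $\Delta^{O(1)}$ will never depend on $B$, and $B$ is chosen large in comparison with them. For $i\geq0$ put
\[
\Delta_i=K^{10\cdot2^i},\qquad T_i=\Delta_i^{30B}.
\]
A pair has \emph{level} $0$ if $\Delta_0^{-2B}<D\leq\Delta_0$, and level $i\geq1$ if $\Delta_i^{-2B}<D\leq\Delta_i^{-B}$. When $i$ is understood we write $\Delta$ and $T$.

Given $q$ and a positive integer $v$, the \emph{complexity} of a reduced fraction $a/b$ is
\[
X=\max\Big(b,\ \frac{|bv\gamma-a|}{v\psi(q)}\Big).
\]

\begin{lemma}\label{lem:structure}
We can discard a subset of $Q$ of mass at most $1$, and \emph{retain} some of the unordered pairs $\{q,r\}$ of remaining elements with $D\leq\Delta_0$ and $A_q\cap A_r\neq\emptyset$ (allowing $q=r$), so that the following hold. The pairs of this kind that are not retained have $\sum\mu(q)\mu(r)/D\ll K^{-9}$. Each retained pair of level $i$ is assigned to a box containing it, and has these properties, also with $q$ and $r$ interchanged.
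\begin{enumerate}
\item[(P1)] $u_q/u_r=\Delta^{O(1)}$ and $r'\psi(q)=D\Delta^{O(1)}$.
\item[(P2)] $\omega(v_q)\ll\log\Delta$, the $T$-smooth part of $v_q$ is at most $T^{O(\log\Delta)}$, and $\sum_{p\mid u_qv_q,\,p>T}1/p\leq T^{-1/2}$.
\item[(P3)] Let $i\geq1$, and let $v$ be the $T$-rough part of $v_q$. Then $r'/v\leq\Delta^{C_0}$, or some fraction has complexity at most $\Delta^{C_0}$ for $(q,v)$. Here $C_0$ does not depend on $B$.
\item[(P4)] If $q$ belongs to two retained pairs of levels at most $i$, then the ratio of their pivots has numerator and denominator at most $T$.
\end{enumerate}
Finally, the capacities of all clouds used at levels at most $i$ have sum at most $\Delta_i^{O(1)}$.
\end{lemma}

\begin{proof}
Split level $i$ into $O(B\log\Delta)$ ranges $t/2<D\leq t$. In each range, apply Proposition~\ref{prop:box} repeatedly with $\eps=1/(2B)$ and $\Lambda=\Delta^3$. Each time, remove the pairs found and assign them to their box. Stop when the mass left over is less than $t/\Delta$. The initial mass is at most $t\Delta^{O(1)}$, and each step removes mass $t^2\Delta^{O(1)}$. So there are at most $\Delta^{O(1)}/t$ boxes, with capacities $t\Delta^{O(1)}$. This gives (P1) and the last assertion.

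Choose $C$, independently of $B$, so that an event of probability $O(\Delta^{-C})$ in each box has total mass $O(t/\Delta)$. We show that (P2) and (P3) fail only on such events. Rejecting these and the leftover pairs then costs $\sum\mu(q)\mu(r)/D\ll\sum_i(\log\Delta_i)/\Delta_i\ll K^{-9}$.

By~\eqref{eq:boxpair}, $N/\varphi(N)\leq K^2$, so $2^{\omega(v)}$ has mean at most $K^2$. The last sum in (P2) has mean $O(1/T)$. Hence (P2) follows from Markov's inequality and~\eqref{eq:rankin}.

For (P3), write $v_q=wv$ with $w$ the $T$-smooth part, and condition on $u_q,v_r,v$. This fixes $q'$. By~\eqref{eq:j}, an overlap forces $\|u_rw(v\gamma)-q'\gamma\|\leq2t$. By (P2), we need consider at most $\Delta$ dyadic ranges $W/2<w\leq W$, and each $w$ has probability at most $2/W$. Apply Lemma~\ref{lem:rotation} with $\sigma=\Delta^{-C-1}$. In each range there are three possibilities: the probability of an overlap is $O(\sigma)$; or $H'W\leq\Delta^{O(1)}$; or $\|kv\gamma\|\leq\Delta^{O(1)}t/(H'W)$ for some $k\leq\Delta^{O(1)}$. Now $r'/v=u_rw\leq H'W$, so $t/(H'W)\leq\Delta^{O(1)}v\psi(q)$ by (P1). The last two possibilities therefore give (P3).

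For (P4), consider two clouds used at levels at most $i$, whose pivots have ratio $N/\tilde N=x/y$ in lowest terms with $y>T$. If $q=Nu/v=\tilde N\tilde u/\tilde v$ lies in both, then $y\mid u\tilde v$. So $u$ or $\tilde v$ is divisible by a divisor of $y$ that is at least $\sqrt y$. By~\eqref{eq:prob}, these $q$ have mass at most $\Delta^{O(1)}d(y)/\sqrt y\leq\Delta^{O(1)-10B}$. There are at most $\Delta^{4B+O(1)}$ ordered pairs of clouds. Discard all such $q$, for all $i$.
\end{proof}

\subsection{The weights}

Suppose $q$ belongs to a retained pair. Fix such a pair of least level $i_0=i_0(q)$, and let $u(q)$ and $v(q)$ be the $T_{i_0}$-rough parts of $u_q$ and $v_q$. The \emph{tails} of $q$ are the integers
\[
v_i(q)=\text{the $T_i$-rough part of }v(q)\qquad(i\geq i_0).
\]
We list them without repetition in order of increasing $i$, so later tails divide earlier ones. By (P4), in \emph{every} retained pair of level $i$ containing $q$, the $T_i$-rough parts of $u_q$ and $v_q$ are those of $u(q)$ and $v(q)$. We use this constantly.

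For a tail $v$, put $\tau=v\psi(q)$. Let $z(v)$ be the largest $T_l$ for which $v$ is $T_l$-rough, with $z(1)=\infty$. Call $v$ \emph{resonant} if $\tau\leq\Delta_0^{-B}$ and some $a/b$ has complexity $X\leq\tau^{-1/10}$ for $(q,v)$. There is only one such fraction. To a resonant tail we attach
\[
\theta=\frac a{bv},\qquad Z=\text{the largest }T_l\leq\min\big(z(v),\tau^{-30}\big).
\]
Then $X=b\max(1,|\gamma-\theta|/\psi(q))$. Also $Z\geq\min(z(v),\tau^{-15})$, and $Z$ does not decrease along the list.

Let $v^+$ be an earlier resonant tail, and mark its data by $+$. If $\theta^+=\theta$, then $b^+\mid b$ and $X^+/b^+=X/b$. If $\theta^+\neq\theta$, then $1/(bb^+v^+)\leq|\theta-\theta^+|$. This gives $2XX^+\tau^+\geq1$, and hence
\begin{equation}\label{eq:conflict}
X\geq(\tau^+)^{-4/5}.
\end{equation}
In particular, $X$ does not decrease along the list, and it at least doubles whenever $(\theta,b)$ changes.

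Put $P(X)=2$ for $X\leq K^{100}$, and $P(X)=(\log X)^{3/2}$ for larger $X$. Given $p\mid q$, take the first resonant tail with $p\leq Z$. If there is one, and it has $p>P(X)$ and $p\nmid ab$, then we sieve $p$ \emph{through this tail}, removing the class $-\theta\bmod p$. No other primes are sieved. If $q$ is in no retained pair, it has no tails and no sieved primes. This defines the functions $f_q$.

For a resonant tail $v$, let $v^+$ now be the last earlier resonant tail with $\theta^+\neq\theta$, and put
\[
Y=\min\big(Z,\max(P(X),Z^+)\big),
\]
with $Z^+=0$ if there is no such tail. Then
\begin{equation}\label{eq:sieved}
w_q(n)>0,\quad p\mid q,\quad Y<p\leq Z\quad\implies\quad p\nmid bvn+a .
\end{equation}
This is clear if $p\mid b$, and it follows from $p\nmid n$ if $p\mid a$. Otherwise $p$ is sieved through a tail having the same $\theta$.

\subsection{The deletions}

For a resonant tail $v$ of $q$, let $A_q^v\supset A_q$ be the union of the disjoint open intervals of radius $\delta_q$ centered at $(k+v\gamma)/(qv)$, $k\in\ZZ$. A point of the $k$th interval has \emph{model point} $(k+a/b)/(qv)$. On $I(q,n)$ we have $k=vn$, and the model point is $(n+\theta)/q$.

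Say that $q$ and $r$ \emph{collide at $v$} if all of the following hold: $v$ is a resonant tail of both, with the same $a/b$; the integer $q'$ is $Y_q$-smooth and $r'$ is $Y_r$-smooth; and $q'r'$ is not one of the powers $1,2,4,\dots$ below $K^{100}$. The subscripts indicate whose tail is meant.

Let $\cS_q^v$ be what remains of $A_q^v$ after deleting
\begin{enumerate}
\item[(i)] the intervals for which $bk+a$ is divisible by a prime $p\mid q$ with $Y<p\leq Z$;
\item[(ii)] the intervals for which $\gcd(bk+a,u(q))>1$;
\item[(iii)] for each $r$ colliding with $q$ at $v$, the points of $A_q^v\cap A_r^v$ whose two model points agree.
\end{enumerate}
For a non-resonant tail put $\cS_q^v=\RR$. Let $g_q=0$ if $q$ was discarded, and $g_q=f_q\prod_v\bone_{\cS_q^v}$ otherwise.

\begin{lemma}\label{lem:mult}
Suppose $v$ is a resonant tail of each of the distinct integers $r_1,\dots,r_s$, with the same $a/b$. Suppose some point lies in every $\cS_{r_l}^v$, with the same model point each time. Suppose also that each prime factor of each $r_l/\gcd(r_l,r_m)$ is at most $Z_{r_l}$ or divides $u(r_l)$. Then $s\ll\log K$.
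\end{lemma}

\begin{proof}
The fractions $(bk_l+a)/r_l$ are equal, so $r_l/\gcd(r_l,r_m)$ divides $bk_l+a$. By (i) and (ii), it is $Y_{r_l}$-smooth. By (iii), no two of the $r_l$ collide at $v$. So all their ratios are powers of $2$ between $K^{-100}$ and $K^{100}$.
\end{proof}

\begin{lemma}\label{lem:cost}
We have $\sum_{q\in Q}\int(f_q-g_q)\ll1$.
\end{lemma}

\begin{proof}
Discarded integers contribute $O(1)$. By~\eqref{eq:sieved}, rule (i) costs nothing. By (P2), $q$ has $O(\log\Delta_{i_0})$ tails, and for each of them rule (ii) removes a proportion at most $T_{i_0}^{-1/2}$ of $A_q$. This is acceptable by~\eqref{eq:basic}.

Consider a collision for which (iii) deletes something. Equality of model points means $(bk+a)r'=(bk'+a)q'$. Comparing also the centers of the two intervals, we get
\begin{equation}\label{eq:coll}
q'\mid bk+a,\qquad b\mid q'-r',\qquad|\gamma-\theta|\,|1/q-1/r|<2\max(\delta_q,\delta_r).
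\end{equation}
In particular, $q'$ is coprime to $bv$. The points deleted from $A_q$ lie in intervals $I(q,n)$ with $n\equiv-\theta\pmod{q'}$, within $\delta_r$ of $(n+\theta)/q+(\gamma-\theta)/r$. This describes a set that depends only on $q,r,\theta$. Its measure is at most
\begin{equation}\label{eq:collcost}
2\gcd(q,r)\min(\delta_q,\delta_r)\leq2\Lambda^{-1/2}\sqrt{\frac{\psi(q)\psi(r)}{q'r'}},
\end{equation}
where $\Lambda$ is the power of $2$ with $\Lambda\leq\max(\delta_q/\delta_r,\delta_r/\delta_q)<2\Lambda$. The same bound holds for $A_r$, so we may label the pair so that $Y_q\geq Y_r$.

Fix $\Lambda$ and a dyadic range $X\leq X_q<2X$. By~\eqref{eq:coll}, $X_r\ll\Lambda X$. So if we group the collisions by $(\theta,b)$, each element of $Q$ occurs in $O(\log2\Lambda X)$ groups. Within a group, \eqref{eq:coll} places $q'/r'$ in the set $\Gamma$ of Lemma~\ref{lem:sparse}. Here $R=X/(4\Lambda b)$ if this is at least $2$, and $R=1$ otherwise. Thus $\max(1,X/(8\Lambda))\leq S\leq2X$. In each of three cases, we bound the sum of~\eqref{eq:collcost} over a group by a multiple of $\sum\psi(q)$, taken over the integers occurring in the group.

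\emph{Case 1: $X_q\leq K^{100}$.} By~\eqref{eq:conflict} there is no tail $v^+$, so $Y_q=2$. Then $q'r'$ is a power of $2$ and is at least $K^{100}$. By Cauchy--Schwarz, the multiple is $O(\Lambda^{-1/2}K^{-50})$.

\emph{Case 2: $X_q>K^{100}$ and $Y_q\leq P(X_q)$.} Since $q'r'\geq S$, Cauchy--Schwarz gives the multiple
\[
\ll\Lambda^{-1/2}S^{-1/10}\prod_{p\leq P(2X)}(1-p^{-2/5})^{-2}\ll\Lambda^{-2/5}X^{-1/10+o(1)}.
\]

\emph{Case 3: $X_q>K^{100}$ and $Y_q=Z^+$.} By~\eqref{eq:conflict}, $\tau^+\geq(2X)^{-5/4}$. So $Z^+\leq(2X)^{38}$, and there are $O(\log X)$ choices for $Z^+$. Refine the groups by fixing $Z^+$ and the common $Z^+$-rough part of $q$ and $r$.

We count the possible $Z^+$-smooth parts of $q$. Each is determined by $qv^+$. Let $\mathcal C(N,H,\tau_0)$ be the cloud used to define $v(q)$. Then $qv^+=Nu/w$ with $u\leq H$ and $w\leq\tau_0/\tau^+$, which gives at most $H\tau_0(2X)^{5/4}$ possibilities per cloud. Moreover $\tau^+\leq\Delta_{i_0}^{-B}$: this holds by definition if $i_0=0$, and because $v_q\psi(q)\leq D$ in the pair defining $v(q)$ otherwise. Hence $\Delta_{i_0}\leq(2X)^{5/(4B)}$. The last assertion of Lemma~\ref{lem:structure} now bounds the number of possibilities by $X^{3/2}$. Lemma~\ref{lem:sparse} gives the multiple
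\[
\ll\Lambda^{-1/2}S^{-1/2}X^{3/8+o(1)}\ll X^{3/8+o(1)}\max(\Lambda,X)^{-1/2}.
\]

Sum over the groups, over $\Lambda$, and over $X$, using $\sum\psi(q)\leq K^2$. Each case contributes $O(1/K)$.
\end{proof}

\subsection{Averaging over translations}

Let $\{q,r\}$ be retained, of level $i$, and suppose $O_j\neq\emptyset$. Consider a prime $p>T$ with $p\mid q$ and $p\nmid q'r'$. Suppose $p$ is sieved for $r$ through a tail with data $\theta$, and define the \emph{offset} of that tail by
\[
\zeta=\frac\theta r-\frac j{\lcm(q,r)},\qquad\text{so that}\qquad\frac{n'+\theta}r=\frac nq+\zeta\quad\text{whenever }nr'-n'q'=j .
\]
The excluded class $n'\equiv-\theta$ corresponds to $n\equiv-q\zeta\pmod p$. Call $p$ \emph{aligned} for $(q,r,j)$ if $w_{q,p}$ vanishes on this class. All other primes are called non-aligned. For $p>T$ with $p\mid q$ and $p\nmid q'r'$, we have
\begin{equation}\label{eq:local}
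W_p(j)\leq\bar w_{q,p},\qquad\text{and}\qquad W_p(j)\leq(1-1/p)\bar w_{q,p}\quad\text{if $p$ is non-aligned}.
\end{equation}
Indeed, in the non-aligned case either $w_{r,p}\leq1-1/p$, or $w_{r,p}$ removes a class on which $w_{q,p}$ takes its maximum.

In the next two lemmas we assume $\psi\leq1/2$ on $Q$, so that the intervals making up $A_q$ are disjoint. For a $T$-rough tail $v$ of $r$, let $G=G(q,v)$ be the largest $z(v)$-rough divisor of $q$ coprime to $u(q)v(q)$. Put
\[
\widetilde O=\widetilde O(q,r,j,v)=(O_j+G^{-1}\ZZ)\cap\cS_r^v\subset A_q .
\]

\begin{lemma}\label{lem:orbit}
We have $v\mid G$. For every measurable set $U$ invariant under translation by $1/G$,
\[
\int_{O_j\cap U}g_qg_r\ll\frac1v\prod_{\substack{p\mid G\\ p\text{ non-aligned}}}\Big(1-\frac1p\Big)\int_{\widetilde O\cap U}f_q .
\]
\end{lemma}

\begin{proof}
Let $N$ be the pivot. For $p\mid G$ we have $\nu_p(G)=\nu_p(q)=\nu_p(N)$. The tail $v$ is the $z(v)$-rough part of $v_r$, and $v_r$ is coprime to $u_qv_q$. Hence $v\mid G$ and $(G/v)\mid\gcd(q,r)$.

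Also $rv/G$ is an integer, divisible by $u_r$ and by the $z(v)$-smooth part of $r$. So translation by $1/G$ preserves $A_r^v$ and respects (i) and (ii). It respects (iii) too: if $r$ collides with $r_1$ at $v$, then $r/\gcd(r,r_1)$ is $z(v)$-smooth, so $G\mid r_1v$. Thus $\cS_r^v$ is invariant.

Take an orbit of $G^{-1}\ZZ$ in $\widetilde O\cap U$. Translation by $m/G$ changes $n$ by $mq/G$, and $q'$ divides $mq/G$ exactly when $v\mid m$. So $O_j$ meets the orbit in one coset of index $v$.

The factors $w_{q,p}(n)$ with $p\nmid G$ are constant on the orbit. The others are independent there, with means $\bar w_{q,p}$. On the coset, the products $w_{q,p}(n)w_{r,p}(n')$ with $p\mid G$ and $p\nmid q'r'$ are independent, with means $W_p(j)$. Apply~\eqref{eq:local} to these. Bound by $1$ all other factors of $w_r$, and the factors of $w_q$ at primes dividing both $G$ and $q'r'$. By (P2), these last primes cost only a constant factor.
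\end{proof}

If $z(v)=T_l$, then $v$ has a prime factor in $(T_l,T_{l+1}]$. Summing first over the divisors $v$ of $G$ with a given $z(v)$, we find that for each $q$,
\begin{equation}\label{eq:sumv}
\sum_{v}\frac1v\prod_{p\mid G(q,v)}\Big(1-\frac1p\Big)\leq1+\sum_{p\mid q}\frac1p\ll\log K .
\end{equation}

At a level $i\geq1$, each retained pair has exactly one $j$ with $O_j\neq\emptyset$.

\begin{lemma}\label{lem:deep}
Fix $q$, a level $i\geq1$, and an integer $v$. Among the retained pairs $\{q,r\}$ of level $i$ with $v_i(r)=v$, any point lies in $\widetilde O(q,r,j,v)$ for at most $O(\log K)$ values of $r$.

Moreover, if such a pair has $q'/v>\Delta^{C_0}$, then $v_i(q)$ and $v_i(r)$ are resonant with complexities at most $\Delta^{O(1)}$, and their model points agree on $O_j$.
\end{lemma}

\begin{proof}
Put $\beta=v_i(q)\gamma$, $\tau=v_i(q)\psi(q)$, and $y=r'/v_i(q)$. Likewise put $\beta'=v\gamma$, $\tau'=v\psi(r)$, and $y'=q'/v$. By~\eqref{eq:j} and (P1),
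\begin{equation}\label{eq:deep}
|j+y\beta-y'\beta'|<2D,\qquad D\Delta^{-O(1)}\leq y\tau,\ y'\tau'\leq D\leq\Delta^{-B}.
\end{equation}
Say $q$ is \emph{$C$-good} if some $a/b$ has complexity at most $\Delta^C$ for $(q,v_i(q))$, and similarly for $r$. If $q$ is $C$-good, then $r$ is $(C+O(1))$-good. This is (P3) when $y'>\Delta^{C_0}$. When $y'\leq\Delta^{C_0}$, it follows from $\|by'\beta'\|\leq3\Delta^CD\leq\Delta^{C+O(1)}\tau'$. The same holds with $q$ and $r$ interchanged.

Let $C_1$ be a large constant independent of $B$, and suppose $q$ is not $C_1$-good. Then neither $q$ nor any partner $r$ is $C_0$-good. By (P3), $y,y'\leq\Delta^{C_0}$ for every partner. Two distinct partners with the same $v$ would have $y_1y_2'\neq y_2y_1'$, because $r/q=yv_i(q)/(y'v)$. Then~\eqref{eq:deep} would give $\|(y_1y_2'-y_2y_1')\beta\|\leq\Delta^{O(1)}\tau$, making $q$ $C_1$-good. So there is at most one partner, and the second assertion is vacuous.

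Now suppose $q$ is $C_1$-good, with fraction $a/b$. Then every partner is $O(1)$-good, with some fraction $a'/b'$. As $B$ is large, these tails are resonant. The fraction $a'/b'$ is the same for all partners, since $b'\leq\Delta^{O(1)}$ and $|\beta'-a'/b'|\leq\Delta^{O(1)-B}$. By~\eqref{eq:deep},
\[
|j+ya/b-y'a'/b'|\leq\Delta^{O(1)}D<1/(bb'),
\]
so the left side vanishes. This says that the model points agree on $O_j$. By translation, they agree on $\widetilde O$. By (P4), the prime factors of $r_1/\gcd(r_1,r_2)$, for two partners $r_1,r_2$, divide $u(r_1)$ or are at most $T\leq Z_{r_1}$. Lemma~\ref{lem:mult} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Section~\ref{sec:notation} and Lemma~\ref{lem:cost}, only the second moment bound in Proposition~\ref{prop:main} remains. Expand the square into the contributions of triples $(q,r,j)$. Each is at most $\Pi_j$, and when $\psi\leq1/2$ it equals $\int_{O_j}g_qg_r$.

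By Lemmas~\ref{lem:overlap} and~\ref{lem:anatomy}, the non-special $j$ contribute $O((\rho K)^2)$. By~\eqref{eq:basic}, \eqref{eq:Pi}, and Lemma~\ref{lem:structure}, the special $j$ of pairs that are not retained contribute $O(1)$. This includes the pairs with $D>\Delta_0$. We must show that the special $j$ of retained pairs contribute $\ll\rho K^{1+O(\eta)}$.

If $\psi>1/2$ on $Q$, then all retained pairs have level $0$ and no prime is sieved. In that case only the level $0$ parts of Steps 1 and 2 below are needed. Everywhere else we may assume $\psi\leq1/2$.

\subsection*{Step 1: few levels matter}

Let $q$ belong to a retained pair of level $i\geq1$. Put $k_q=\omega(v_i(q))$, and define the integer $m_q\geq0$ by
\[
\Delta_i^{2^{m_q}}\leq\frac1{v_i(q)\psi(q)}<\Delta_i^{2^{m_q+1}}.
\]
For fixed $q$, the number $k_q$ determines $v_i(q)$, and then $m_q$ determines $i$. So at most $h+1$ levels have \emph{depth} $k_q+m_q$ equal to $h$. By symmetry, we may order each pair so that $r$ has at least the depth of $q$.

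Fix $q$, $i$, and $s\geq0$. We claim that the partners $r$ with $k_r\geq s$ or $m_r\geq s$ contribute $O(K^32^{-s}\psi(q))$. We use Lemmas~\ref{lem:orbit} and~\ref{lem:deep} with $v=v_i(r)$. For $k_r\geq s$, the claim follows from
\[
\sum_{v\mid q,\ \omega(v)\geq s}\frac1v\leq2^{-s}\sum_{v\mid q}\frac{2^{\omega(v)}}v\leq2^{-s}K^2 .
\]
For $m_r\geq s$, we may assume $2^s\geq10B$, since the case $s=0$ just proved covers bounded $s$. By~\eqref{eq:deep}, $y'=q'/v\geq\Delta^{2^s-3B}$. So the second assertion of Lemma~\ref{lem:deep} applies. Equality of the model points gives $y'\mid b'(bv_i(q)n+a)$ on $O_j\cap I(q,n)$, where $a/b$ belongs to the tail $v_i(q)$ and $b'\leq\Delta^{O(1)}$. The prime factors of $y'$ above $T$ divide $u(q)$. Hence, by rule (ii), $g_q$ vanishes on $O_j$ outside
\[
U=\bigcup\Big\{I(q,n):\text{the $T$-smooth part of }\gcd\big(q,bv_i(q)n+a\big)\text{ is at least }\Delta^{2^{s-1}}\Big\}.
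\]
This set is invariant under $1/G$. For uniform $n$ modulo $q$, that smooth part satisfies~\eqref{eq:prob}. So~\eqref{eq:rankin} gives $\Leb(U)\ll2^{-s}\psi(q)$. The claim follows because $\sum_{v\mid q}1/v\leq K$.

Take $2s=\max(k_q+m_q,40\log K)$ and sum over $i$ and $q$. The pairs in which $r$ has depth greater than $40\log K$ contribute $O(1)$, and we drop them. Writing $\tau_i(r)=v_i(r)\psi(r)$, we now have the following.
\begin{enumerate}
\item[(a)] For each $q$, only $O(\log^2K)$ levels $i$ occur.
\item[(b)] Every partner has $\omega(v_i(r))\ll\log K$.
\item[(c)] For fixed $q$ and $i$, the number $\log T+|\log\tau_i(r)|$ lies in one of $O(\log K)$ dyadic ranges.
\end{enumerate}
These statements include level $0$. There (b) is part of (P2). For (c), properties (P1), (P2), and (P4) give $\log(u(q)\tau_0(r))=O(\log^2K)$.

Call a tail of $r$ \emph{heavy} for $(q,r,j)$ if the aligned primes sieved through it have $\sum1/p\geq\eta$. A heavy tail is resonant and $T$-rough. Call the triple heavy if it has a heavy tail, and \emph{light} otherwise. Its \emph{critical tail} $v$ is the last heavy tail in the first case, and $v_i(r)$ in the second.

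Aligned primes above $z(v)$ are sieved through $T$-rough tails that are not heavy. By (b), they have $\sum1/p\ll\eta\log K$. So for the critical tail, Lemma~\ref{lem:orbit} gives
\begin{equation}\label{eq:crit}
\int_{O_j}g_qg_r\ll K^{O(\eta)}\,\frac1v\prod_{p\mid G}\Big(1-\frac1p\Big)\int_{\widetilde O}f_q .
\end{equation}

\subsection*{Step 2: light triples}

At levels $i\geq1$, combine~\eqref{eq:crit} with Lemma~\ref{lem:deep}, \eqref{eq:sumv}, and (a). The total is $\ll K^{O(\eta)}\sum_q\int f_q\ll\rho K^{1+O(\eta)}$.

At level $0$, \eqref{eq:local} and (P2) give
\[
W(j)\ll K^{O(\eta)}\prod_{p\mid q,\ p>T_0}\Big(1-\frac1p\Big)^3\ll\rho^3K^{O(\eta)}.
\]
Now use~\eqref{eq:Pi}, and Proposition~\ref{prop:box} with $\eps=\eta$. The special light triples contribute
\[
\ll\rho K^{O(\eta)}\sum_{\text{level }0}\frac{\mu(q)\mu(r)}D\ll\rho K^{O(\eta)}\sum_tK^{1+\eta}t^{-\eta}\ll\rho K^{1+O(\eta)},
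\]
where $t$ runs over $O(\log K)$ dyadic values with $t\geq K^{-20B}$.

\subsection*{Step 3: heavy triples}

Fix $q$, $i$, and $v$, and consider the heavy triples $(q,r,j)$ of level $i$ with critical tail $v$. From now on, $a/b$, $X$, $\tau$, and the offset $\zeta$ refer to the tail $v$ of $r$. By~\eqref{eq:crit}, \eqref{eq:sumv}, and (a), it suffices to prove
\begin{equation}\label{eq:goal}
\sum_{r,j}\int_{\widetilde O(q,r,j,v)}f_q\ll\eta^{-1}(\log K)^4\int f_q .
\end{equation}
Let $G_0$ be the largest $T$-rough divisor of $q$ coprime to $u(q)v(q)$. It is a multiple of $G$, and it divides each pivot that occurs. We prove~\eqref{eq:goal} separately on each orbit $\mathcal O\subset A_q$ of $G_0^{-1}\ZZ$. Let $\mathcal Z$ be the set of offsets of those triples for which $O_j$ meets $\mathcal O$.

\emph{There are few offsets.} Take such a triple, with pivot $N$, and a point $x\in\mathcal O\cap I(q,n)$. Then $\xi=n/q+\zeta$ satisfies
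\[
bNu_r\xi\in\ZZ,\qquad|\xi-x|\leq2X\delta_r/b .
\]
These hold on $O_j$, where $\xi=(n'+\theta)/r$, and they are preserved by translation by $1/G_0$. For two triples with $\zeta_1\neq\zeta_2$, the number
\[
J=b_1b_2\lcm(N_1,N_2)u_{r_1}u_{r_2}(\zeta_1-\zeta_2)
\]
is therefore a non-zero integer.

Let $u_q$ refer to $N_1$. By (P1) and (P4), we have $\lcm(N_1,N_2)\leq TN_1$ and $u_{r_2}\leq\Delta^{O(1)}Tu_q$. By~\eqref{eq:boxpair}, $N_1u_qu_{r_1}\delta_{r_1}\leq\Delta$. The same holds with the indices exchanged. It follows that $|J|\leq X_1X_2T^3$.

Suppose $p$ is aligned and sieved through $v$ in both triples, and $q\zeta_1\equiv q\zeta_2\pmod p$. Since $\nu_p(q)=\nu_p(N_1)$, we get $p\mid J$. Also $p$ exceeds $T$, $(\log X_1)^{3/2}$, and $(\log X_2)^{3/2}$. As $J$ has $O(\log X_1X_2T)$ prime factors, these primes have $\sum1/p\ll T^{-1/3}$.

For each $\zeta\in\mathcal Z$ choose one triple. Form the set of pairs $(p,-q\zeta\bmod p)$, where $p$ runs over its aligned primes sieved through $v$, and give such a pair weight $1/p$. Each set has weight at least $\eta$, and any two meet in weight $O(T^{-1/3})$. Their union has weight at most $2\log K$, because $w_{q,p}$ has at most two zeros. If there were $\lceil3\eta^{-1}\log K\rceil$ of these sets, inclusion--exclusion would give a larger union. Therefore
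\begin{equation}\label{eq:offsets}
\#\mathcal Z\ll\eta^{-1}\log K .
\end{equation}

\emph{Each offset is used few times.} Fix $\zeta\in\mathcal Z$ and $x\in\mathcal O\cap I(q,n)$. We count the triples with offset $\zeta$ and $x\in\widetilde O$. Here $r$ determines $j$, and $x$ has the same model point $\xi=n/q+\zeta$ in every $A_r^v$. Sort these $r$ into \emph{classes} $s\leq\log(1/\tau)<2s$, with $s$ a power of $2$. Note that $\tau\leq\Delta^{-B}$ and $\tau_i(r)\leq\Delta_0$.

Within a class the fraction $a/b$ is constant, since $b\leq e^{s/5}$ and $|v\gamma-a/b|\leq e^{-9s/10}$. Put $v^*(r)=v_i(r)/v=\tau_i(r)/\tau$. This integer is $z(v)$-smooth and at most $e^{3s}$. For $r_1,r_2$ in the class, (P4) shows that a prime factor of $r_1/\gcd(r_1,r_2)$ divides $u(r_1)$, or is at most $T$, or divides $v^*(r_2)$. In the last two cases it is at most $Z_{r_1}$. By Lemma~\ref{lem:mult}, each class has $O(\log K)$ members.

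To count the classes, let $\mathfrak d=\mathfrak d(x)$ be the greatest common divisor of $G_0$ and the numerator of $q\xi=n+q\zeta$. We have $brv\xi\in\ZZ$ and $v^*(r)\mid G_0$. Also $\nu_p(rv)=\nu_p(q)-\nu_p(v^*(r))$ for $p\mid v^*(r)$. Hence $e=v^*(r)/\gcd(v^*(r),b)$ divides $\mathfrak d$. Since $b\leq\tau^{-1/10}$, we have $\tau^{1/10}v^*(r)\leq e\leq v^*(r)$. Together with $\tau\leq\Delta^{-B}$ and $\tau_i(r)\leq\Delta_0$, this gives
\[
\log(1/\tau)\asymp\big(\log T+|\log\tau_i(r)|\big)+\log e .
\]
If $e>1$ has largest prime factor $p$, then $\log p\leq\log e\leq\Omega(\mathfrak d)\log p$. So by (c), the number of classes is $O(\log K+\Omega(\mathfrak d)^2)$.

Finally, let $x$ range over $\mathcal O$, weighted by $f_q$. The valuations $\nu_p(\mathfrak d)$ are independent, and $\Pr(p^l\mid\mathfrak d)\ll p^{-l}$. By~\eqref{eq:basic}, $\Omega(\mathfrak d)^2$ has mean $O(\log^2K)$. So each offset is used $O(\log^3K)$ times on average. With~\eqref{eq:offsets}, this proves~\eqref{eq:goal}. Proposition~\ref{prop:main} and Theorem~\ref{thm:main} follow.\qed

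\section{Proofs of Theorems~\ref{thm:sharp} and~\ref{thm:forms}}\label{sec:rest}

For a finitely supported $\psi$, let $U(\psi,\gamma)$ be the union of the intervals $I(q,n)$ with $\gcd(n,q)=1$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Constants in this proof may depend on $\gamma$. Let $\lambda\geq1$. We construct a function $\psi$, supported on a finite set of arbitrarily large integers with $\varphi(q)/q\asymp e^{-\lambda}$, such that
\begin{equation}\label{eq:example}
\Leb(U(\psi,\gamma))\ll e^{-2\lambda}\sum\psi(q).
\end{equation}
The size of $\sum\psi(q)$ can be prescribed up to a factor of $2$.

This is enough. For each $h\geq1$, take $\lambda$ so large that $F(\varphi(q)/q)\geq2^he^{-2\lambda}$ on the support. Arrange that $e^{-2\lambda}\sum\psi(q)\asymp2^{-h}$, and that the supports for different $h$ are disjoint. The sum of these functions makes the series diverge, and its limsup set is null by the Borel--Cantelli lemma.

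First let $\gamma=a/b\neq0$. We use the double sieve observed in~\cite{HMP,HL}, on a different support. Let $k=\lceil e^{3\lambda}\rceil$. Let $N$ be a product of distinct large primes, all exceeding $k+|a|b$, with $\lambda\leq\sum_{p\mid N}1/p\leq\lambda+1$. Put
\[
Q=\{N/v:v\mid N,\ \omega(v)=k\},\qquad\psi(q)=\delta q\quad(q\in Q),
\]
where $\delta>0$ is free. Then $\varphi(q)/q\asymp e^{-\lambda}$ on $Q$.

We count the centers $(bn+a)/(bq)$ modulo $1$ with $\gcd(n,q)=1$. For each $q$, those with $\gcd(bn+a,q)=1$ number $q\prod_{p\mid q}(1-2/p)\ll e^{-2\lambda}q$. Every other center is a multiple of $v/(bN)$ for some $v\mid N$ with $\omega(v)=k+1$. The number of these is at most
\[
b\sum_{v\mid N,\ \omega(v)=k+1}\frac Nv\leq\frac{b(\lambda+1)}{k+1}\sum_{q\in Q}q\ll e^{-2\lambda}\sum_{q\in Q}q .
\]
All the intervals have radius $\delta$, so~\eqref{eq:example} holds.

Now let $\gamma$ be irrational. We transfer the example for the shift $1$ by means of primes in a Bohr set. Such primes are used for related constructions in~\cite{HeR}. Take $N,Q,\delta,\psi$ as above, for the shift $1$. By Vinogradov's theorem~\cite{V}, the prime multiples of the irrational number $\gamma/N$ are equidistributed modulo $1$. So there is a finite set of primes $\ell>N$ with $1\leq\sum1/\ell\leq2$, each satisfying $|\ell\gamma-m_\ell|<\delta$ for some integer $m_\ell\equiv1\pmod N$. Let $L$ be their product, and define
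\[
\psi^*(qL/\ell)=\delta q/\ell\qquad(q\in Q,\ \ell\mid L\text{ prime}).
\]
The totient ratios on the support are still $\asymp e^{-\lambda}$, and $\sum\psi\leq\sum\psi^*\leq2\sum\psi$.

Suppose $|(qL/\ell)x-n-\gamma|<\delta q/\ell$ with $n$ coprime to $qL/\ell$. Put $n_1=\ell n+m_\ell-1$. Then $|qLx-n_1-1|<2\delta q$, and $n_1\equiv\ell n\pmod q$ is coprime to $q$. So multiplication by $L$ maps $U(\psi^*,\gamma)$ into $U(2\psi,1)$. This map preserves Lebesgue measure on the circle, so~\eqref{eq:example} holds for $\psi^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
As in~\cite{Rforms}, we separate the directions. We may assume that $\psi$ is supported in one closed orthant. For a primitive vector $\be$ in it, let $\psi_\be(q)=\psi(q\be)$. If some $\psi_\be$ satisfies~\eqref{eq:div}, apply Theorem~\ref{thm:main} to $\be\cdot\x$. Otherwise, truncate each $\psi_\be$ to a finite support while keeping the total series divergent.

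We claim that $\sum_\be\Leb(U(\psi_\be,\gamma))=\infty$. Choose primes $p_\be$ so that the sets $p_\be\cdot\operatorname{supp}\psi_\be$ are disjoint, and put $\psi^*(p_\be q)=\psi_\be(q)$ on them. Then $\psi^*$ satisfies~\eqref{eq:div}. Every $x\in W'(\psi^*,\gamma)$ has $p_\be x\in U(\psi_\be,\gamma)$ for infinitely many $\be$. The claim follows from Theorem~\ref{thm:main} and the Borel--Cantelli lemma.

Distinct $\be,\be'$ are linearly independent, so $\x\mapsto(\be\cdot\x,\be'\cdot\x)$ is a surjective homomorphism of tori. The events $\be\cdot\x\in U(\psi_\be,\gamma)$ are therefore pairwise independent. Their measures have a divergent sum, so almost every $\x$ lies in infinitely many of them.
\end{proof}

\end{document}
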